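# Convergence to the stochastic Burgers equation from non-gradient and degenerate microscopic dynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the stochastic Burgers equation from weakly asymmetric nearest neighbour exclusion processes on the circle with general local rates. The symmetric dynamics is only required to be reversible for the Bernoulli measures and to have a mobile cluster. Its rates may vanish and need not satisfy the gradient condition. The drift is any local function that respects the constraints, so the invariant measures are in general unknown. The main difficulty is to build a substitute for them. We do so by solving the corrector equations to third order, using a decay estimate for the symmetric dynamics that we obtain by compactness. We then prove a second order Boltzmann-Gibbs principle for the resulting measure.

## 1. Introduction

The Kardar-Parisi-Zhang (KPZ) equation [KPZ] models a randomly growing interface. The slope of the interface solves the stochastic Burgers equation (SBE)
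$$d\mathcal Y_t=D\,\Delta\mathcal Y_t\,dt-\tfrac\lambda2\,\nabla(\mathcal Y_t^2)\,dt+\sqrt{2\chi D}\;\nabla d\mathcal W_t.\tag{1.1}$$
The weak universality conjecture predicts that (1.1) describes the density fluctuations of one-dimensional conservative systems on the spatial scale $n$, when the asymmetry is of order $n^{-1/2}$.

Bertini and Giacomin [BG] proved this for the simple exclusion process, using a microscopic Cole-Hopf transformation. Gonçalves and Jara [GJ] found a more flexible route. Their second order Boltzmann-Gibbs principle shows that limit points are *energy solutions* of (1.1). In the formulation of Gubinelli and Jara [GuJ], these solutions are unique by the work of Gubinelli and Perkowski [GP].

The hypotheses of this method have been weakened several times. Zero-range models and initial laws of bounded relative entropy are treated in [GJSe], and the spectral gap assumption is removed in [GJSi]. Blondel, Gonçalves and Simon [BGS] allow the rates to vanish, for the porous medium models of [GLT]. Gonçalves, Ricciuti and Schütz [GRS] treat a model whose invariant measure is an explicit, non-product Gibbs measure. All these works assume the *gradient condition* and know an invariant measure. The non-gradient case is listed as an open problem in [GRS]. The two restrictions are linked, since adding a uniform bias to non-gradient rates destroys the invariance of the Bernoulli measures.

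The closest result without an explicit invariant measure is due to Yang [Y]. He adds to the weakly asymmetric simple exclusion process on the circle a general local drift of relative size $n^{-1}$, which is too weak to affect the non-linearity. He leaves open the critical size $n^{-1/2}$, and predicts that the drift then changes the quadratic term.

In this article we remove both restrictions, for the models of [BGS] and for all other non-cooperative constraints. On the circle, we prove convergence to (1.1) for exchange rates $c+n^{-1/2}a$, where $c$ may be degenerate and non-gradient and $a$ is a general local drift. The coefficients are given by Green-Kubo type formulas. For constant $c$, this confirms the prediction of [Y] for the density field near equilibrium. When the Bernoulli measures are invariant, the proof also works on the whole line, and thus contains the main theorem of [BGS].

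Two limitations remain. We do not treat the line when the Bernoulli measures are not invariant. Also, our initial laws have bounded relative entropy, which excludes the deterministic initial data allowed in [Y].

The proof constructs a measure that is so nearly invariant that the process started from it is close, in total variation, to a stationary one. Correcting the reference measure by local functions is a classical idea for non-gradient systems [V, FUY]. Here we need three orders of correction and a fast rate of convergence. The quantitative homogenization results of [FGW, GY], for non-degenerate rates, give a small unspecified exponent. We obtain the rate we need from a compactness iteration in the spirit of Avellaneda and Lin [AL], carried out in the chaos expansion. We also borrow the path argument of [BT, GLT, BGS], the cutoff estimate of [JLQY] and the multi-scale scheme of [GJ].

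Section 2 describes the models and Section 3 states the theorem. Section 4 deduces it from three results, which are proved in Sections 6 and 7. Section 5 contains the estimates on the symmetric dynamics.

## 2. The microscopic dynamics

### 2.1. Description of the model

Configurations $\eta$ belong to $\{0,1\}^{\mathbb T_n}$, where $\mathbb T_n=\mathbb Z/n\mathbb Z$, or to $\{0,1\}^{\mathbb Z}$. Local functions with support much shorter than $n$ are viewed as functions on either space. Let $\tau_x$ be the shift, $\tau=\tau_1$, and $\Gamma_f=\sum_x\tau_xf$. Let $\eta^{x,y}$ be $\eta$ with the values at $x$ and $y$ exchanged, and put
$$\nabla_{x,y}f(\eta)=f(\eta^{x,y})-f(\eta),\qquad\nabla_x=\nabla_{x,x+1}.$$
We write $f\sim f'$ if $f-f'=(\tau-1)h$ with $h$ local.

Fix two local functions $c\ge0$ and $a$, and write $c_x=\tau_xc$, $a_x=\tau_xa$. We assume:

**(A1)** $c(\eta^{0,1})=c(\eta)$, and $a$ vanishes wherever $c$ does.

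For $\gamma\ge\frac12$ and $\varepsilon=n^{-\gamma}$, the generator is
$$L_n=\sum_x\mathsf r_x\nabla_x=S+\varepsilon A,\qquad\mathsf r_x=c_x+\varepsilon a_x,\qquad S=\sum_xc_x\nabla_x.$$

### 2.2. Reference measures

Let $\nu_\sigma$ be the Bernoulli product measure of density $\sigma$, and let $\chi(\sigma)=\sigma(1-\sigma)$. These measures are reversible for $S$. They are invariant for $L_n$ if $\tilde a\sim a$, where $\tilde a(\eta)=a(\eta^{0,1})$. We do not assume this.

Fix $\rho\in(0,1)$, and write $\nu=\nu_\rho$, $\chi=\chi(\rho)$, $\bar\eta_x=\eta_x-\rho$. Norms $\|\cdot\|_p$ and conditional expectations $E$ refer to $\nu$. Derivatives $\partial_\sigma$ are taken at $\rho$ unless stated otherwise. On $\mathbb Z$, put $P_t=e^{tS}$ and
$$\mathcal E(f)=\tfrac12\sum_x\nu\big(c_x(\nabla_xf)^2\big).$$
Let $E_R$ be the conditional expectation given the sites of $[-R,R]$. For an interval $B$, let $\mathcal G_B$ be generated by the sites outside $B$ and the number of particles in $B$.

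The functions $\Psi_\Lambda=\prod_{x\in\Lambda}(\bar\eta_x/\sqrt\chi)$, with $\Lambda$ finite, form an orthonormal basis. Let $\Pi_{\le k}$ be the projection on degrees $|\Lambda|\le k$. By hypercontractivity, $\|f\|_p\le C_p^k\|f\|_2$ if $f$ has degree at most $k$.

For $f=\sum\hat f(\Lambda)\Psi_\Lambda$, define $\mathfrak m_k(f)=\sum_{|\Lambda|=k}\hat f(\Lambda)$. If $f$ is supported in $B$, then
$$\nu_\sigma(f)=\sum_k\mathfrak m_k(f)z^k,\quad z=\frac{\sigma-\rho}{\sqrt\chi},\qquad E[f|\mathcal G_B]=\sum_k\mathfrak m_k(f)\,\mathbf b_{k,B},\tag{2.1}$$
where $\mathbf b_{k,B}=\binom{|B|}k^{-1}\sum_{\Lambda\subset B,\,|\Lambda|=k}\Psi_\Lambda$. We call $f$ *null* if all the $\mathfrak m_k(f)$ vanish. The functions $Sg$ and $(\tau-1)h$ are null, and so is any function that is antisymmetric under an exchange.

If $f$ depends on $r$ sites of $B$, then $\mathfrak m_k(f)^2\le\binom rk\|f\|_2^2$. Hence
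$$\|E[f|\mathcal G_B]\|_2\le r|B|^{-1}\|f\|_2\quad\text{if }\mathfrak m_0(f)=\mathfrak m_1(f)=0.\tag{2.2}$$
If $f$ is centred and supported in an interval of length $r$, the Marcinkiewicz-Zygmund inequality gives, for $p\ge2$,
$$\Big\|\sum_x\theta_x\tau_xf\Big\|_p\le C_p\sqrt r\,\|\theta\|_{\ell^2}\|f\|_p.\tag{2.3}$$

### 2.3. Blocked configurations

Since $c$ may vanish, some configurations may never move. Our second assumption is that the model is non-cooperative (compare [BT, Sh]).

**(A2)** There are a word $\mathsf w$ in the letters $0,1$, called the *mobile cluster*, and an integer $k_0$ with the following property. Any occurrence of $\mathsf w0$, $\mathsf w1$ or $\mathsf w01$ in a configuration can be turned into $0\mathsf w$, $1\mathsf w$ or $\mathsf w10$ respectively, leaving the rest unchanged, by at most $k_0$ exchanges within distance $k_0$, each with $c_x>0$.

This holds whenever $c>0$. It holds with $\mathsf w=1^m$ for the models of [BGS], and with $\mathsf w=11$ for the non-gradient constraint $c=\max(\eta_{-1},\eta_2)$. We enlarge $k_0$ so that $c$ and $a$ are supported in $[-k_0,k_0]$.

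Let $\mathcal O_B$ be the event that $B$ contains at least $2+|B|/C_0$ disjoint copies of $\mathsf w$. For $C_0$ large enough, $\nu(\mathcal O_B^c)\le Ce^{-|B|/C}$.

### 2.4. Density current

Let $\mathsf e=\eta_0-\eta_1$. The current through the bond $\{0,1\}$ is $\mathsf r_0\mathsf e$, and the current of $S$ is $j=c\,\mathsf e$. The gradient condition, which we do not impose, reads $j\sim0$.

For local $g$, put $\omega^g=\mathsf e-\nabla_0\Gamma_g$. Let $\omega_\sigma$ be the element of least norm in the closure of $\{\omega^g\}$ in $L^2(c\,\nu_\sigma)$. The diffusion coefficient and the flux are
$$D(\sigma)=\frac{\nu_\sigma(c\,\omega_\sigma^2)}{2\chi(\sigma)},\qquad F(\sigma)=\nu_\sigma(a\,\omega_\sigma).\tag{2.4}$$
For a uniform bias $a=b\,c\,\mathsf e$, this gives the Einstein relation $F=2b\chi D$. We write $D=D(\rho)$.

## 3. Main results

### 3.1. Definitions

Given a velocity $\mathbf v_n$, the density fluctuation field is
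$$\mathcal Y^n_t(H)=\frac1{\sqrt n}\sum_xH\Big(\frac{x-\mathbf v_nt}n\Big)\,\bar\eta_x(tn^2).$$
Test functions belong to $C^\infty(\mathbb R/\mathbb Z)$ on the circle and to the Schwartz space on the line. We call the model *reflection symmetric* if $c$ is even and $a$ is odd under $x\mapsto1-x$.

### 3.2. Stationary energy solutions of the stochastic Burgers equation

**Definition 3.1.** A pair $(\mathcal Y,\mathcal A)$ of continuous, adapted, distribution-valued processes is a stationary energy solution of (1.1) if the following holds for all $H$.

1. Each $\mathcal Y_t$ is a white noise of variance $\chi$.
2. $\mathcal A(H)$ starts at $0$ and has zero quadratic variation, and
$$\mathcal M_t(H)=\mathcal Y_t(H)-\mathcal Y_0(H)-D\int_0^t\mathcal Y_s(H'')\,ds-\mathcal A_t(H)$$
is a martingale with quadratic variation $2\chi Dt\|H'\|_{L^2}^2$.
3. For every $T$, the pair $(\mathcal Y_{T-t},\mathcal A_{T-t}-\mathcal A_T)$ satisfies (2) in its own filtration.
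4. $\mathcal A_t(H)=\frac\lambda2\lim_{\delta\to0}\int_0^t\!\int(\mathcal Y_s*\iota_\delta)^2H'\,du\,ds$, where $\iota_\delta=\delta^{-1}\iota(\cdot/\delta)$, $\iota\in L^1\cap L^2$ and $\int\iota=1$.

We use two results of [GP] (Proposition 2.2 and Theorem 2.4 there, and Section 2.3 for the circle). Under (1)–(3), the limit in (4) exists and does not depend on $\iota$. Under (1)–(4), $\mathcal Y=\Xi(\mathcal Y_0,\mathcal W)$, where $\mathcal W$ is the noise defined by $\mathcal M$ and $\Xi$ is the Cole-Hopf solution map. For $\lambda=0$, $\Xi$ is the Ornstein-Uhlenbeck solution map.

On the circle, the conserved mass $\mathsf m=\mathcal Y_0(1)$ can be reduced to zero by passing to $\mathcal Y_t(\cdot+\lambda\mathsf mt)-\mathsf m$.

### 3.3. Statement of the convergence result

**Theorem 3.2.** *Assume* (A1) *and* (A2), *and let $\rho\in(0,1)$ and $\gamma\ge\frac12$. Then $D>0$, and $F$ has a second order Taylor expansion at $\rho$, which defines $F'(\rho)$ and $F''(\rho)$. There is a constant $\mathbf v_*$, equal to $0$ for reflection symmetric models, such that the following holds with*
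$$\mathbf v_n=n^{2-\gamma}F'(\rho)+n^{2-2\gamma}\mathbf v_*.$$
*Start the process on $\mathbb T_n$ from $\nu_\rho$. Then $\mathcal Y^n$ converges in distribution, in the Skorokhod topology,*

1. *if $\gamma>\frac12$, to the stationary Ornstein-Uhlenbeck process solving* (1.1) *with $\lambda=0$;*
2. *if $\gamma=\frac12$, to the stationary energy solution of* (1.1) *with $\lambda=F''(\rho)$.*

*More generally, suppose that the initial laws $\pi_n$ have bounded relative entropy with respect to $\nu_\rho$, and that $\mathcal Y_0^n$ converges in law to $\mathcal Y_0$. Then $\mathcal Y^n$ converges to $\Xi(\mathcal Y_0,\mathcal W)$, with $\mathcal W$ independent of $\mathcal Y_0$.*

*If $\tilde a\sim a$, the same statements hold on $\mathbb Z$, with $\mathbf v_*=0$.*

**Remark 3.3.** The models of [BGS] have $c=\frac12c^m_{0,1}$ and $a=b\,c\,\mathsf e$. Then $\tilde a\sim a$, $\omega_\sigma=\mathsf e$, $D=\frac m2\rho^{m-1}$ and $F(\sigma)=bm\sigma^m(1-\sigma)$. The sign of our quadratic term is that of the conservation law with flux $F$. It is opposite to the sign printed in [BGS].

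## 4. Strategy of the proof

### 4.1. Conventions

For functions or numbers depending on $n$, we write $f\prec\lambda$ if $\|f\|_p\le n^\kappa\lambda$ for all $p<\infty$, all $\kappa>0$ and $n$ large, uniformly in the other parameters. We write $f\prec\lambda c$ if in addition $f$ vanishes where $c$ does.

We call $f$ *negligible* if $f\prec n^{-K}$ for all $K$, and we omit negligible errors. If $f\prec\lambda$, a negligible modification achieves $\|f\|_\infty\le n^{o(1)}\lambda$. We make such modifications freely.

A function is *$R$-local* if it depends only on sites within distance $R(\log n)^C$ of the origin. Set
$$\kappa_0=10^{-5},\qquad N=40/\kappa_0,\qquad\ell=n^{1/3+\kappa_0}.$$
Sums over $R$ run over the powers of $2$ up to $\ell$. Once the correctors have been built, we enlarge $\ell$ by a power of $\log n$ so that they are supported in $[-\ell,\ell]$. This does not affect bounds written with $\prec$.

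A function $f$ supported in $[-C\ell,C\ell]$ is *regular* if $\sum_x\theta_x\tau_x(f-\nu(f))\prec\|\theta\|_{\ell^2}$ for all $\theta$. By (2.3), $\sum_Rf_R$ is regular if each $f_R$ is $R$-local and $f_R\prec R^{-1/2}$.

Weights $\theta$ are *admissible* if $\sum\theta_x=0$ and
$$\sum_x\big(|\theta_x|+\theta_x^2+n^2(\theta_{x+1}-\theta_x)^2\big)\le Cn.$$

### 4.2. The three ingredients

**Proposition 4.1 (Decomposition of the current).** *We have $D>0$, and $F$ has a second order expansion at $\rho$. There are functions supported in $[-\ell,\ell]$ such that*
$$j=Sg+(\tau-1)h+\phi.$$
*Here $g=\sum_Rg_R$, where $g_R\prec R^{-5/2}$ is $R$-local, $h$ is regular, and $\phi\prec\ell^{-9/2}$. With $\mathsf f=a\mathsf e-Ag$,*
$$\nu(c(\omega^g)^2)\to2\chi D,\qquad\partial_\sigma\nu_\sigma(h)\to-D,\qquad\partial_\sigma^2\nu_\sigma(h)=O(1),$$
$$\partial_\sigma\nu_\sigma(\mathsf f)=F'(\rho)+o(n^{-1/2}),\qquad\partial^2_\sigma\nu_\sigma(\mathsf f)\to F''(\rho).$$

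For a probability measure $\mu$, define $\mathcal E_\mu$ as $\mathcal E$ with $\mu$ in place of $\nu$, and set
$$\|V\|_*=\sup\{\mu(Vf):\ n^2\mathcal E_\mu(f)+\mu(f^2)\le1\}.$$

**Proposition 4.2 (An almost invariant measure).** *On $\mathbb T_n$ there is a measure $\mu\propto e^\Phi\nu$, where $\Phi=\Gamma_\varphi$ and $\varphi$ is supported in $[-\ell,\ell]$, with the following properties. Put $\mathsf r^*_x(\eta)=\mathsf r_x(\eta^{x,x+1})e^{\nabla_x\Phi(\eta)}$.*

1. *$d\mu/d\nu$ and its inverse are bounded in every $L^p(\nu)$, $p<\infty$. Under $\mu$, the density field converges to a white noise of variance $\chi$.*
2. *$\|\nabla_0\Phi\|_\infty\to0$, and $\sqrt n(\mathsf r_0^*-c)=\sum_R\zeta_R$, where $\zeta_R\prec R^{-1}c$ is $R$-local.*
3. *$W=\sum_x(\mathsf r^*_x-\mathsf r_x)$ satisfies $\|W\|_*=o(n^{-2})$.*

Note that $\mu(L_nf)=\mu(Wf)$ for all $f$. For $r\ge\ell$, define
$$Q_r=r^{-2}\sum_{x,y}\bar\eta_{-x}\bar\eta_y,$$
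where $x$ and $y$ range over $(2N\ell,\,2N\ell+r]$.

**Theorem 4.3 (Second order Boltzmann-Gibbs principle).** *There are linear functionals $\alpha_1,\alpha_2$, defined on functions supported in $[-C\ell,C\ell]$, with the following properties.*

1. *If $f$ is regular, the $\alpha_k(f)$ are bounded and $\theta$ is admissible, then for small $\delta$,*
$$\limsup_{n\to\infty}\Big\|\sum_x\theta_x\tau_x\big(f-\alpha_1(f)\bar\eta_0-\alpha_2(f)Q_{\delta n}\big)\Big\|_*\le C\sqrt\delta.$$
2. *We always have $|\alpha_k(f)|\le C\ell\|f\|_2$. If $f$ is regular and $\partial_\sigma\nu_\sigma(f)$ and $\partial^2_\sigma\nu_\sigma(f)$ are bounded, then $\alpha_k(f)=\partial_\sigma^k\nu_\sigma(f)/k!+o(1)$. Moreover,*
$$\alpha_1(\mathsf f)=F'(\rho)+\varepsilon\mathbf v_*+o(n^{-1/2}),$$
*with $\mathbf v_*$ as in Theorem 3.2.*
3. *Suppose that $f\sim\sum_{i\le n}f_i$, where $|f_i|\le n$ and each $f_ie^\Phi$ is antisymmetric under an exchange. Then $\alpha_k(f)=O(n^{-2})$.*

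We also use the Kipnis-Varadhan inequality [KLO, Lemma 2.4], whose forward-backward proof allows time-dependent integrands. For a stationary Markov process with law $m$ and Dirichlet form $\mathcal D$, and for $t_1-t_0\le1$,
$$\mathbb E\sup_{t_0\le t\le t_1}\Big|\int_{t_0}^tV_s\,ds\Big|^2\le C\int_{t_0}^{t_1}\sup\{m(V_sf)^2:\mathcal D(f)+m(f^2)\le1\}\,ds.\tag{4.1}$$

### 4.3. Comparison with a stationary process

Let $\mathbb P_\mu$ and $\mathbb P^*_\mu$ be the laws of the processes with rates $\mathsf r$ and $\mathsf r^*$, started from $\mu$ and run up to time $Tn^2$.

**Lemma 4.4.** *There is a stationary Markov process with marginal $\mu$ and Dirichlet form at least $\frac12\mathcal E_\mu$, whose law $\tilde{\mathbb P}$ has the following property. In total variation, $\tilde{\mathbb P}$ is $o(1)$-close to $\mathbb P_\mu$, and its time reversal is $o(1)$-close to $\mathbb P^*_\mu$.*

*Proof.* Let $u$ satisfy $\mu(Wf)=\mu(uf)+n^2\mathcal E_\mu(u,f)$ for all $f$. Then $\mu(u)=0$ and $\mu(u^2)+n^2\mathcal E_\mu(u)=\|W\|_*^2$. We add two kinds of jumps to $L_n$:

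- exchanges at rate $\mathsf s_x=\frac12n^2c_x(1+e^{\nabla_x\Phi})(\nabla_xu)_-$;
- jumps at rate $u_+(\eta)$ to a configuration sampled from $u_-\mu/\mu(u_-)$.

They contribute $-n^2\mathcal E_\mu(u,f)$ and $-\mu(uf)$ to $\mu(L_nf)$. Hence $\mu$ is invariant for the new process.

The relative entropy of $\tilde{\mathbb P}$ with respect to the process without the extra exchanges is at most
$$Tn^2\sum_x\mu(\mathsf s_x^2/\mathsf r_x)\le CTn^4\|W\|_*^2\to0.$$
The expected number of jumps of the second kind is at most $Tn^2\|W\|_*\to0$. Pinsker's inequality gives the first claim. The reversed process is obtained in the same way from $\mathsf r^*$ and $-u$, so the same bounds apply. ∎

### 4.4. Proof of Theorem 3.2

Let $\lambda=F''(\rho)\mathbf 1_{\gamma=1/2}$. We first start from $\mu$. By Lemma 4.4, we may use martingales under $\mathbb P_\mu$ or $\mathbb P_\mu^*$, and estimate errors under $\tilde{\mathbb P}$. Item (1) of Definition 3.1 follows from Proposition 4.2(1) and the translation invariance of $\mu$.

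*Proof of (2).* Let $\theta_x$ and $\theta'_x$ be the discrete gradient and Laplacian of $x\mapsto H((x-\mathbf v_nt)/n)$, multiplied by $n$ and $n^2$ respectively. Both are admissible. Define
$$U_t=\mathcal Y^n_t(H)-n^{-3/2}\sum_x\theta_x\tau_xg,$$
$$J=\sqrt n\big(\mathsf r_0\mathsf e-L_ng-(\tau-1)h\big)=\sqrt n(\varepsilon\mathsf f+\phi).$$
Then $U-\mathcal Y^n(H)\to0$ uniformly, and $J$ is regular. Summation by parts gives, up to $o(1)$ in $L^2(\mu)$,
$$(\partial_t+n^2L_n)U_t=-n^{-1/2}\sum_x\theta'_x\tau_xh+\sum_x\theta_x\tau_x\big(J-n^{-3/2}\mathbf v_n\bar\eta_0\big).\tag{4.2}$$

By Theorem 4.3 and (4.1), the first term may be replaced by $D\mathcal Y^n_t(H'')$. By Theorem 4.3(2),
$$n^{-3/2}\mathbf v_n=\alpha_1(J)+o(n^{-1/2}),\qquad\alpha_2(J)\to\lambda/2.$$
Let $\mathcal A^n$ be the time integral of the second term of (4.2). Let $\mathcal A^{n,\delta}$ be the time integral of $\frac\lambda2\sum_x\theta_x\tau_xQ_{\delta n}$. For $t-s\le1$, Theorem 4.3(1), (4.1) and (2.3) give
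$$\limsup_n\tilde{\mathbb E}\sup_{s\le t'\le t}\big|(\mathcal A^n-\mathcal A^{n,\delta})_{s,t'}\big|^2\le C\delta(t-s),\qquad\tilde{\mathbb E}|\mathcal A^{n,\delta}_{s,t}|^2\le C(t-s)^2/\delta,\tag{4.3}$$
where the double index denotes an increment. Thus $\mathcal A^n$ is tight, with continuous limits. Taking $\delta$ of order $\sqrt{t-s}$ shows that every limit satisfies $\mathbb E|\mathcal A_{s,t}|^2\le C(t-s)^{3/2}$. It therefore has zero quadratic variation.

Since $\ell^2/n$ is polynomially small, $\nabla_xU_t=n^{-3/2}(\theta_x\tau_x\omega^g+O(n^{-1/4}))$. Hence the Dynkin martingale of $U$ has vanishing jumps. Its predictable quadratic variation is
$$\int_0^tn^{-1}\sum_x\theta_x^2\,\tau_x\big(c(\omega^g)^2\big)\,ds+o(1).$$
By (2.3) and Proposition 4.1, this converges to $2\chi Dt\|H'\|_{L^2}^2$.

The martingale central limit theorem and Mitoma's criterion now give tightness of $(\mathcal Y^n,\mathcal A^n)$. Item (2) holds for every limit point, because martingales with bounded jumps remain local martingales in the limit [JS, Section IX.1].

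*Proof of (3).* Define $J^*$ as $J$, with $\mathsf r^*$ in place of $\mathsf r$. It is regular by Proposition 4.2(2), and
$$J+J^*\sim\sqrt n\Big((\mathsf r_0+\mathsf r_0^*)\mathsf e-\sum_x(\mathsf r_x+\mathsf r^*_x)\nabla_xg\Big).$$
The function $(\mathsf r_x+\mathsf r_x^*)e^\Phi$ is invariant under the exchange of $x$ and $x+1$. Theorem 4.3(3) therefore gives $\alpha_k(J^*)=-\alpha_k(J)+O(n^{-2})$. Reversing time also reverses the velocity of the frame. So the proof of (2), applied under $\mathbb P^*_\mu$, gives (3).

*Proof of (4).* The limit of $\mathcal A^{n,\delta}$ is the integral of $\frac\lambda2H'$ against the product of the averages of $\mathcal Y$ over the intervals of length $\delta$ to the left and to the right. We have
$$xy=2\Big(\frac{x+y}2\Big)^2-\frac{x^2}2-\frac{y^2}2,$$
and the limit in (4) does not depend on $\iota$. Thus (4) follows from (4.3).

*Initial laws.* By Proposition 4.2(1) and the entropy bound, $Z_n=d\pi_n/d\mu$ is uniformly integrable under $\mu$. Include $Z_n$ in the limit above, with its limit $Z$ measurable at time $0$. The noise $\mathcal W$ is then independent of $(Z,\mathcal Y_0)$, and $\mathcal Y=\Xi(\mathcal Y_0,\mathcal W)$. Reweighting by $Z$ changes only the law of $\mathcal Y_0$. This proves the theorem on the circle.

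*The line.* If $\tilde a\sim a$, take $\Phi=0$ and $\tilde{\mathbb P}=\mathbb P_\nu$. Lemma 4.4 is not needed. The proof of Theorem 4.3 applies on $\mathbb Z$ with $\varphi=0$ and gives $\mathbf v_*=0$. The rest is unchanged. ∎

## 5. Estimates for the symmetric dynamics

In this section we work on $\mathbb Z$. Let $\mathcal E_B$ be the part of $\mathcal E$ carried by the bonds within distance $k_0$ of $B$. Let $2^kB$ be the interval of length $2^k|B|$ with the same centre as $B$.

### 5.1. Path argument

**Lemma 5.1.** *For $x,y\in B$, we have $\nu\big(\mathbf 1_{\mathcal O_B}(\nabla_{x,y}f)^2\big)\le C|B|\,\mathcal E_B(f)$.*

*Proof.* Suppose that a copy of $\mathsf w$ sits at a given position in $B$ and avoids $x$ and $y$. Bring it next to $x$, use it to carry the letter at $x$ to $y$ and the letter at $y$ back to $x$, and return it to its place. This takes $O(|B|)$ moves of the types in (A2), and each location is used $O(1)$ times. The successive permutations of sites are deterministic, so they preserve $\nu$.

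By Cauchy-Schwarz, the integral of $(\nabla_{x,y}f)^2$ over this event is at most $C|B|\mathcal E_B(f)$. Sum over the at most $|B|$ positions of the copy. On $\mathcal O_B$, at least $|B|/C_0$ of these events occur. ∎

**Lemma 5.2.** *If $E[u|\mathcal G_B]=0$, then*
$$|\nu(uf)|\le C|B|\,\|u\|_2\,\mathcal E_B(f)^{1/2}+C\|u\|_\infty\sum_{k\ge1}e^{-2^k|B|/C}\,\mathcal E_{2^kB}(f)^{1/2}.$$

*Proof.* Reveal the sites $i\in B$ from left to right, starting from $\mathcal G_B$, and write $u=\sum_id_i$ as a sum of martingale differences. The average of $d_i(\eta^{i,y})$ over $y\in B$, $y\ge i$, is the conditional expectation of $d_i$ given the past. It therefore vanishes, and
$$\nu(uf)=-\sum_{i\in B}\operatorname*{avg}_{y\ge i}\ \nu(d_i\nabla_{i,y}f).\tag{5.1}$$
On $\mathcal O_B$, use Lemma 5.1 and $\sum_i\|d_i\|_2^2=\|u\|_2^2$. Off $\mathcal O_B$, split according to the first $k$ for which $\mathcal O_{2^kB}$ occurs, and use Lemma 5.1 in $2^kB$. ∎

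Taking $u=f-E[f|\mathcal G_B]$ gives
$$\|f-E[f|\mathcal G_B]\|_2\le C|B|\,\mathcal E_B(f)^{1/2}+Ce^{-|B|/C}\|f\|_\infty.\tag{5.2}$$

Let $\|\phi\|_{-1}$ be the best constant in
$$\Big|\nu\Big(f\sum_x\theta_x\tau_x\phi\Big)\Big|\le\|\phi\|_{-1}\|\theta\|_{\ell^2}\,\mathcal E(f)^{1/2}.$$
If $\phi$ is null and supported in $B$, Lemma 5.2 gives
$$\|\phi\|_{-1}\le C|B|^{3/2}\|\phi\|_2+Ce^{-|B|/C}\|\phi\|_\infty.\tag{5.3}$$
The constants here and in the next lemma are locally uniform in $\rho$.

**Lemma 5.3.** *We have $D>0$. If $j=Sg+(\tau-1)h+\phi$ with $g,h$ local, then*
$$\|\omega^g-\omega_\rho\|_{L^2(c\nu)}+|\partial_\sigma\nu_\sigma(h)+D|\le C\|\phi\|_{-1}.$$

*Proof.* Let $X=\sum_xx\bar\eta_x$, so that $\nabla_0X=\mathsf e$. For $\psi$ null, $f$ local and $\beta\in\mathbb R$, we claim that
$$|\nu(\psi(\beta X+\Gamma_f))|\le\|\psi\|_{-1}\|\beta\mathsf e+\nabla_0\Gamma_f\|_{L^2(c\nu)}.\tag{5.4}$$
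To see this, take $\theta_x=H'(x/K)$ and the test function $\sum_x(\beta KH(x/K)\bar\eta_x+\theta_x\tau_xf)$, with $H$ smooth and compactly supported. Divide by $K$ and let $K\to\infty$.

For $\psi=\mathsf e$ and $\beta=1$, the left side of (5.4) equals $\chi$. Hence $D>0$.

Next, reversibility gives
$$\nu(c\,\omega^g\nabla_0\Gamma_f)=-2\nu(\phi\Gamma_f),\qquad\nu(c\,\omega^g\mathsf e)=-2\chi\,\partial_\sigma\nu_\sigma(h)-2\nu(\phi X).$$
The difference $\omega^g-\omega_\rho$ lies in the closure of $\{\nabla_0\Gamma_f\}$, and $\omega_\rho$ is orthogonal to this space. So the first identity and (5.4) bound $\omega^g-\omega_\rho$. The second identity concludes, since $\nu(c\,\omega_\rho\mathsf e)=2\chi D$. ∎

### 5.2. Localization

The following version of the cutoff estimate of [JLQY] needs no lower bound on $c$.

**Lemma 5.4.** *If $f$ is supported in $[-r,r]$ and $2\le p<\infty$, then*
$$\|(1-E_{r+d})P_tf\|_p\le C_p\exp\big(-\min(d,d^2/t)/C_p\big)\|f\|_p.$$

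*Proof.* We may work in a large finite volume and then pass to the limit. Let $\operatorname{rad}\Lambda=\max_{x\in\Lambda}|x|$ and $0<s\le1$. Let $\mathsf M$ multiply $\Psi_\Lambda$ by $e^{s(\operatorname{rad}\Lambda-r)_+}$. Define $\mathsf M_x$ in the same way, with $\max(\operatorname{rad}\Lambda,|x|+k_0)$ in place of $\operatorname{rad}\Lambda$. Then $\mathsf M_x$ commutes with $c_x$ and $\nabla_x$.

The operator $\nabla_x(\mathsf M^2-\mathsf M_x^2)$ kills $\Psi_\Lambda$ unless $|x|-1\le\operatorname{rad}\Lambda<|x|+k_0$. Hence $y_x=\mathsf M_x^{-1}\nabla_x(\mathsf M^2-\mathsf M_x^2)u$ satisfies $\sum_x\|y_x\|_2^2\le Cs^2\|\mathsf Mu\|_2^2$. It follows that
$$2\mathcal E(u,\mathsf M^2u)=\sum_x\nu\big(c_x(\nabla_x\mathsf M_xu)^2+c_x\,y_x\nabla_x\mathsf M_xu\big)\ge-Cs^2\|\mathsf Mu\|_2^2.$$
Thus $\|\mathsf MP_tf\|_2\le e^{Cs^2t}\|f\|_2$. Optimizing in $s$ gives the case $p=2$. For general $p$, interpolate the operator $(1-E_{r+d})P_tE_r$ between $L^2$ and $L^\infty$. ∎

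Such tail bounds pass to $Sf$, because $\|\nabla_xf\|_p\le2\|f-E_{|x|-2}f\|_p$.

### 5.3. Linear fluctuations

For $c>0$, the next lemma and its consequence for equilibrium fluctuations are classical [V, FUY, F]. We give a proof that allows degenerate rates.

**Lemma 5.5.** *For every $\delta>0$ there are local $g,h$ such that $\|j-Sg-(\tau-1)h\|_{-1}\le\delta$.*

*Proof.* For centred $f$, put $\langle\!\langle f\rangle\!\rangle^2=\sum_x\nu(f\tau_xf)$. The semigroup $P_t$ is symmetric for this seminorm, and $|\nu(j\Gamma_f)|^2\le-C\nu(Sf\,\Gamma_f)$. By the spectral theorem, $\int_0^\infty\langle\!\langle P_Tj\rangle\!\rangle^2dT<\infty$. Since $\int^\infty dT/(T\log T)=\infty$, there is a sequence $T\to\infty$ along which
$$T\log T\,\langle\!\langle P_Tj\rangle\!\rangle^2\to0.$$

Let $r=\lceil K\sqrt{T\log T}\rceil$, $g=-E_r\int_0^TP_tj\,dt$ and $\phi_0=j-Sg$. The function $\phi_0$ is local and null. For $K$ large, Lemma 5.4 gives $\langle\!\langle\phi_0-P_Tj\rangle\!\rangle\le1/T$. Hence $r\langle\!\langle\phi_0\rangle\!\rangle\to0$.

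Now set
$$\phi=\frac1r\sum_{y=1}^r\tau_y\sum_\Lambda\hat\phi_0(\Lambda)\Psi_{\Lambda-\min\Lambda}.$$
Then $\phi\sim\phi_0$. The $r$ translates are orthogonal, so $\|\phi\|_2^2=\langle\!\langle\phi_0\rangle\!\rangle^2/r$. The part of $\phi_0$ with a given value of $\min\Lambda$ is a difference of two conditional expectations, so $\|\phi\|_\infty$ is polynomial in $T$. By (5.3), $\|\phi\|_{-1}\le Cr\langle\!\langle\phi_0\rangle\!\rangle+o(1)\to0$. ∎

Let $\mathcal H=\bigoplus_{k\ge0}L^2_{\rm sym}(\mathbb R^k)$, and let $T_t$ act as $e^{tD\Delta}$ on each component. Define an isometry $I_R:L^2(\nu)\to\mathcal H$ by sending $\Psi_\Lambda$ to the normalized indicator of the union of the cubes $\prod_i[x_i/R,(x_i+1)/R)$, taken over all orderings $(x_i)$ of $\Lambda$. For a symmetric Schwartz function $G$ on $\mathbb R^k$, put
$$G^R=\sqrt{k!}\,R^{-k/2}\sum_{|\Lambda|=k}G(\Lambda/R)\Psi_\Lambda,$$
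so that $I_RG^R\to G$.

**Proposition 5.6.** *Let $R\to\infty$. Suppose that $\|f_R\|_2\le1$, that $\|f_R\|_\infty\le R^K$, and that $\lim_{m\to\infty}\limsup_R\|f_R-E_{mR}f_R\|_2=0$. If $I_Rf_R\to f$ weakly, then $I_RP_{tR^2}f_R\to T_tf$ in norm, for every $t>0$.*

*Proof. Step 1: weak convergence.* Take the decomposition of Lemma 5.5, with remainder $\phi$. Run the $S$-dynamics from $\nu$, and define $U_s$ as in Section 4.4 with $n=R$, zero velocity and test function $H_s=e^{(t-s)D\Delta}H$. Up to $o(1)$,
$$(\partial_s+R^2S)U_s=\sqrt R\sum_x\theta_x\tau_x\phi-R^{-1/2}\sum_x\theta'_x\tau_x(h+D\bar\eta_0).$$
By (4.1), the time integral of the first term is $O(\delta)$ in $L^2$.

In the second term, the constant part of $h$ drops out. The part proportional to $\bar\eta_0$ is $O(\delta)$ by Lemma 5.3. Let $h'$ be the rest, so that $\mathfrak m_0(h')=\mathfrak m_1(h')=0$. Split it as $(h'-E[h'|\mathcal G_B])+E[h'|\mathcal G_B]$. The first part vanishes as $R\to\infty$, by (5.3) and (4.1). The second contributes $O(|B|^{-1/2})$, by (2.2) and (2.3).

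The martingale converges to a Gaussian variable independent of the initial state, with variance $\nu(c(\omega^g)^2)\int_0^t\|H'_s\|^2ds$. Letting $\delta\to0$, the fields at times $0$ and $tR^2$ converge jointly to those of the stationary Ornstein-Uhlenbeck process. All their moments are bounded.

For $G=H^{\otimes k}$, the function $G^R$ is asymptotically a Hermite polynomial in the field. Hence $\nu(G_1^RP_{tR^2}G_2^R)\to\langle G_1,T_tG_2\rangle$ for such functions. Expanding the square gives
$$\|P_{tR^2}G^R-(T_tG)^R\|_2\to0.$$
By the symmetry of $P_t$, the weak convergence in the statement follows.

*Step 2: compactness.* Let $u=P_{tR^2}f_R$, so that $\mathcal E(u)\le1/(tR^2)$. By Lemma 5.4, $u$ is close to $E_{mR}u$ when $m$ is large.

Next we control the degree. Pair each $x\in[-mR,mR]$ with $x'=x+2mR+1$, and let $\mathsf T=\prod_x(1+s\nabla_{x,x'})$ with $s\le\frac12$. The factors commute, so Lemma 5.1 gives
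$$\|u-\mathsf Tu\|_2^2\le\tfrac s2\sum_x\|\nabla_{x,x'}u\|_2^2\le Csm^2/t+o(1).$$
The operator $E_{mR}\mathsf TE_{mR}$ multiplies $\Psi_\Lambda$ by $(1-s)^{|\Lambda|}$ for $\Lambda\subset[-mR,mR]$. Taking $s$ small and then $k$ large, we find that $u$ is close to $\Pi_{\le k}E_{mR}u$.

Finally, cut $[-mR,mR]$ into blocks $B$ of length $\delta R$. The projections $E[\cdot|\mathcal G_B]$ commute with each other and with $\Pi_{\le k}E_{mR}$. By (5.2), applying all of them changes $u$ by $O(\delta)+o(1)$. The image of the resulting function under $I_R$ is within $o(1)$ of a fixed finite-dimensional space of step functions. So the sequence $I_Ru$ is relatively compact. ∎

## 6. The correctors

### 6.1. Multi-scale analysis

We measure the size and the localization of a function by
$$\mathcal N_{p,R}(f)=\|f\|_p+\sup_{m\ge1}e^{\sqrt m}\|f-E_{mR}f\|_p.$$
By Lemma 5.4, $P_t$ is bounded for this norm, uniformly in $R$ and $t\le R^2$. It preserves every $\mathfrak m_k$.

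**Theorem 6.1.** *Let $R_0$ be a power of $2$. Let $\phi$ be supported in $[-R_0,R_0]$, with $\mathfrak m_k(\phi)=0$ for $k\le8$. For $R=R_0,2R_0,4R_0,\dots$ there are functions $\phi_R,g_R$ and $h_R$, with $h_R$ supported in $[-R,R]$, such that $\phi_{R_0}=\phi$ and*
$$\phi_R=Sg_R+(\tau-1)h_R+\phi_{2R},\qquad\mathfrak m_0(g_R)=\mathfrak m_1(g_R)=0.$$
*For all $p\ge2$ and $\kappa>0$, the norms $\mathcal N_{p,R}$ of $\phi_R$, $Sg_R$, $R^{-2}g_R$ and $R^{-1}h_R$ are at most*
$$C_{p,\kappa}\,(R_0/R)^{9/2-\kappa}\big(\|\phi\|_p+R_0^{-10}\|\phi\|_\infty\big).$$

*Proof. Step 1: the recursion.* For a symmetric kernel $f_k$ on $\mathbb R^k$, consider the formal power series $\int f_k(x)e^{\xi\cdot x}dx$. Call $f\in\mathcal H$ *flat* if, for each $k$, this series has no term of degree $d$ with $k+2d<9$.

Let $s_1=\sum\xi_i$ and $s_2=\sum\xi_i^2$. A symmetric homogeneous polynomial of degree $d\ge1$ with $k+2d<9$ belongs to the ideal generated by $s_1$ and $s_2$, because either $k\le2$ or $d\le2$. For $k=1$, it is a multiple of $s_1$. The operators $-\sum_i\partial_i$ and $T_1-1$ multiply the series by $s_1$ and by $e^{Ds_2}-1$.

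Consequently, if $\int f_k=0$ for $k\le8$, we can find smooth symmetric kernels $G_1,G_2$, supported in $(-1,1)^k$, such that
$$f+\sum_i\partial_iG_1-(T_1-1)G_2\quad\text{is flat}.$$
We can take $G_1$ of degree at most $8$, and $G_2$ with components of degrees between $2$ and $8$. We choose them to depend linearly on the finitely many moments that occur in the definition of flatness.

Given $\phi_R$, apply this to $f=I_R\phi_R$, and define
$$h_R=RG_1^R,\qquad\tilde\phi_R=\phi_R-(\tau-1)h_R-(P_{R^2}-1)G_2^R,$$
$$\phi_{2R}=P_{R^2}\tilde\phi_R,\qquad g_R=\int_0^{R^2}P_t(G_2^R-\tilde\phi_R)\,dt.$$
The identities in the statement follow, and $\mathfrak m_k(\phi_{2R})=0$ for $k\le8$.

The moments of $I_R\phi_R$ are bounded by $C\mathcal N_{p,R}(\phi_R)$. By hypercontractivity, so are the norms $\mathcal N_{p,R}$ of $\tilde\phi_R$, $\phi_{2R}$, $Sg_R$, $R^{-2}g_R$ and $R^{-1}h_R$. Also
$$\|\phi_{2R}\|_\infty\le\|\phi_R\|_\infty+CR^5\mathcal N_{p,R}(\phi_R).$$
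Put $\mathcal N'_R=\mathcal N_{p,R}(\phi_R)+R^{-10}\|\phi_R\|_\infty$, so that $\mathcal N'_{2R}\le C\mathcal N'_R$. It suffices to find a power of two $M$ such that, for all large $R$ and all possible $\phi_R$,
$$\mathcal N'_{MR}\le M^{-9/2+\kappa}\mathcal N'_R.\tag{6.1}$$

*Step 2: passing to the limit.* Fix $M$, and consider any sequence of data with $\mathcal N'_R\le1$ and $R\to\infty$. Along a subsequence, $I_R\phi_R$ converges weakly. Its moments converge too, thanks to the tail bound. By Proposition 5.6, $I_R\tilde\phi_R$ converges weakly to a flat $\tilde f$.

Flatness is preserved by $T_t$ and by dilations. So, by induction, the corrections made at the scales $2R,\dots,MR/2$ tend to zero. With $t=(M^2-1)/3$, we obtain
$$\phi_{MR}=P_{tR^2}\tilde\phi_R+o(1)\quad\text{in the norm }\mathcal N_{p,MR}.$$
We claim that, with $C_p$ independent of $M$,
$$\limsup_R\|P_{tR^2}\tilde\phi_R\|_p\le C_pM^{-9/2}.\tag{6.2}$$

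Fix an integer $k\ge9(p-1)$. By hypercontractivity and Proposition 5.6, the part of degree at most $k$ is asymptotically bounded by $C_p\|T_t\Pi_{\le k}\tilde f\|$. If a kernel on $\mathbb R^i$ has a Fourier transform of order $O(|\xi|^d)$, its image under $T_t$ has norm $O(M^{-i/2-d})$. Flatness and the tail bound therefore give $C_pM^{-9/2}$.

For the higher degrees, consider $\mathsf K=(1-\Pi_{\le k})P_{tR^2}E_{mR}$. On kernels of degree $i$ supported in $[-m,m]^i$, the norm of $T_t$ is at most $\min(1,Cm/M)^{i/2}$. By Proposition 5.6,
$$\limsup_R\|\mathsf Ku_R\|_2\le(Cm/M)^{k/2}$$
whenever $\|u_R\|_2\le1$ and $\|u_R\|_\infty$ is polynomially bounded. Also, $\mathsf K$ is bounded on $L^{2p}$ by a constant depending only on $k$ and $p$.

Now let $\|u_R\|_p\le1$, with $\|u_R\|_\infty$ polynomially bounded. The analytic family $\operatorname{sgn}(u_R)|u_R|^{p/p(\zeta)}$ in the proof of the Riesz-Thorin theorem also has polynomially bounded supremum norm. That proof therefore applies between $L^2$ and $L^{2p}$, with weight $1/(p-1)$ on $L^2$. It gives
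$$\limsup_R\|\mathsf Ku_R\|_p\le C_p(m/M)^{9/2}.$$
Apply this to the shells $(E_{mR}-E_{(m-1)R})\tilde\phi_R$, whose norms are $O(e^{-\sqrt{m-1}})$, and sum over $m$. This proves (6.2).

*Step 3: tails.* Splitting $\tilde\phi_R$ at distance $mMR/2$ and using Lemma 5.4, we get
$$\|(1-E_{mMR})P_{tR^2}\tilde\phi_R\|_p\le Ce^{-\sqrt{mM/2}}+Ce^{-m/C}\le C_Ke^{-K\sqrt m}$$
for any $K$, provided that $M\ge2K^2$. Together with (6.2), this yields
$$\limsup_R\mathcal N_{p,MR}(\phi_{MR})\le C_{p,K}M^{-\frac92(1-1/K)}.$$
The supremum part of $\mathcal N'_{MR}$ is at most $M^{-10}+o(1)$. Choosing $K$ and then $M$ large proves (6.1). ∎

When we use Theorem 6.1, we sum its identities up to a final scale and replace $g_R$ by $E_{R\log^3n}\,g_R$. This changes $g_R$ and $Sg_R$ negligibly. We then define the remainder by the resulting identity between local functions.

### 6.2. Proof of Proposition 4.1

Apply Theorem 6.1 to $j$, up to the scale $\ell$. This gives the decomposition and the bounds on $g$, $h$ and $\phi$. The remainder $\phi$ is null. Up to negligible errors, the $g_R$ do not depend on $n$, and their bounds hold with $R^\kappa$ in place of $n^\kappa$.

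For $|\sigma-\rho|\le\ell^{-1/2}$, the density of $\nu_\sigma$ with respect to $\nu$ on $C\ell$ sites is bounded in every $L^p$. So (5.3), applied at density $\sigma$, gives $\|\phi\|_{-1}\prec\ell^{-3}$. Lemma 5.3 yields the two limits involving $D$. Since $\nu_\sigma(\mathsf f)=\nu_\sigma(a\omega^g)$, it also yields
$$|\nu_\sigma(\mathsf f)-F(\sigma)|\prec\ell^{-3}.\tag{6.3}$$

Next, $\mathcal E(g_R)\le\|g_R\|_2\|Sg_R\|_2\le CR^{-7+\kappa}$. By Cauchy-Schwarz,
$$\|Ag_R\|_2\le CR^{-3+\kappa},\qquad|\mathfrak m_k(Ag_R)|\le C_kR^{k/2-3+\kappa}.\tag{6.4}$$
Hence the Taylor coefficients of $\nu_\sigma(\mathsf f)$ of order $k\le2$ converge, at the rate $\ell^{k/2-3+\kappa}$. The Taylor remainder is $\prec|\sigma-\rho|^3$ for $|\sigma-\rho|\le\ell^{-1/2}$.

Given $\sigma$, choose $n$ so that $\ell^{-1/2}$ is comparable to $|\sigma-\rho|$. Then (6.3) gives the expansion of $F$, with the stated coefficients. Finally, $\sum_R|\mathfrak m_2(h_R)|<\infty$, which bounds $\partial^2_\sigma\nu_\sigma(h)$. ∎

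### 6.3. Bilinear terms

Let $\mathcal R=(1-R^2S)^{-1}$. It is a Markov operator, and by Lemma 5.4 it preserves $R$-locality up to negligible errors. We call $g$ a *piece of scale $R$ and size $\lambda$* if it is $R$-local and
$$g\prec\lambda,\qquad\mathcal R\big((Sg)^2\big)\prec\lambda^2R^{-4}.$$
The functions $g_R$ of Theorem 6.1 are pieces. For any piece, $\|Sg\|_2\prec\lambda R^{-2}$. Using $\mathcal E(g)\le\|g\|_2\|Sg\|_2$, we get
$$\nabla_0\Gamma_g\prec\lambda R,\qquad\|\sqrt c\,\nabla_0\Gamma_g\|_2^2\prec\lambda\|g\|_2/R.\tag{6.5}$$

The first part of the next lemma alone would leave the third order correction exactly borderline. The small gain in the second part is what lets us reach $\gamma=\frac12$. Set $\beta=1/400$.

**Lemma 6.2.** *Let $g$ be a piece of scale $R$ and size $\lambda$, and let $\zeta\prec c$ be $R$-local.*

1. *We have $\zeta\nabla_0\Gamma_g\sim Su+v$, where $u=-R^2v$ is a piece of scale $R$ and size $\lambda R^{3/2}$.*
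2. *Let $r_0=R^{1/100}$. Suppose that $\zeta=\zeta'+\zeta''$, where $\zeta'\prec c$ is $r_0$-local and $\zeta''\prec r_0^{-3/2}c$. Then $\|v\|_4\prec\lambda R^{-1/2-\beta}$.*

*Proof.* Take $\lambda=1$. Put $V=\sum_x\tau_x\zeta\,\nabla_xg$, so that $V\sim\zeta\nabla_0\Gamma_g$. Put $v=\mathcal RV$, so that $V=Su+v$. By Cauchy-Schwarz,
$$V^2\le n^{o(1)}R\sum_xc_x(\nabla_xg)^2=n^{o(1)}R\,\big(S(g^2)-2gSg\big).$$
Since $\mathcal RS=R^{-2}(\mathcal R-1)$, we get $\mathcal R(V^2)\prec R^{-1}$. This proves (1).

For (2), we may assume that $R$ exceeds a small power of $n$. By interpolation with $v\prec R^{-1/2}$, it suffices to prove $\|v\|_1\prec R^{-1/2-1/100}$. By duality, this amounts to
$$|\nu(fV)|\prec R^{-1/2-1/100}$$
for $f=\mathcal Rf_0$, where $f_0$ is $R$-local and $|f_0|\le1$. Such an $f$ is $R$-local, with $|f|\le1$ and $\mathcal E(f)\le R^{-2}$. Lemma 5.1 with $|B|=\log^2n$ removes the constraint from the energies:
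$$\sum_x\big(\|\nabla_xf\|_2^2+\|\nabla_xg\|_2^2\big)\prec R^{-2}.$$
In particular, $\zeta''$ contributes at most $r_0^{-3/2}R^{-1/2}$. So we assume that $\zeta$ is $r_0$-local.

The antisymmetric part $\zeta^-=-\frac12\nabla_0\zeta$ is null. Apply Theorem 6.1 to it, up to the scale $r_1=r_0^2$. This gives $\zeta^-=Sg'+(\tau-1)h+\phi$, with $g'\prec r_1$ and $\phi\prec r_0^{-9/2}$ null. Since $Sg'\sim c\nabla_0\Gamma_{g'}$ and $\mathsf e=-(\tau-1)\bar\eta_0$, we can write
$$\zeta=c\nabla_0\Gamma_{g'}+\bar\zeta\,\mathsf e+\hat\zeta,\qquad\hat\zeta^-=(\tau-1)\hat h+\phi,\qquad\mathfrak m_0(\hat h)=\mathfrak m_1(\hat h)=0.$$
Here $\bar\zeta$ is a constant, all the functions are $r_1$-local, and $\bar\zeta,\hat\zeta,\hat h\prec r_1^4$. We treat the three parts of $\zeta$ in turn.

*The gradient part.* Let $G$ be the centred sum of the translates of $g'$ that lie near the support of $g$. By (2.3), $G\prec r_1^2\sqrt R$. The discrete product rule gives
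$$\sum_x\nu(fc_x\nabla_xG\,\nabla_xg)=-2\nu(fG\,Sg)-\sum_x\nu(Gc_x\nabla_xf\,\nabla_xg)\prec r_1^2R^{-3/2}.$$

*The part $\bar\zeta\,\mathsf e$.* This is an estimate of graded sector type (compare [SVY]). Let $\mathsf d_xg=g|_{\eta_x=1}-g|_{\eta_x=0}$ and $\mathsf e_x=\tau_x\mathsf e$. Write $\nabla_xg=\mathsf e_x\delta_x$, where $\delta_x$ does not depend on $\eta_x,\eta_{x+1}$. Then
$$\delta_x=\mathsf d_{x+1}g-\mathsf d_xg-\mathsf e_x\,\mathsf d_x\mathsf d_{x+1}g.$$
Decompose $\mathsf e_x\nabla_xg=(\mathsf e_x^2-2\chi)\delta_x+2\chi\delta_x$. The first term has zero mean over $\eta_x,\eta_{x+1}$. In the second, the sum of $\mathsf d_{x+1}g-\mathsf d_xg$ telescopes to zero, and what remains is antisymmetric. Therefore
$$\Big|\sum_x\nu(f\,\mathsf e_x\nabla_xg)\Big|\le C\sum_x\Big(\|\nabla_xg\|_2\big(\|\mathsf d_xf\|_2+\|\mathsf d_{x+1}f\|_2\big)+\|\mathsf d_xg\|_2\|\nabla_xf\|_2\Big).$$
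Exchanging $x$ with a site outside the support of $f$ and using Lemma 5.1, we get $\|\mathsf d_xf\|_2^2\prec R^{-1}$. The same holds for $g$. So this part contributes $\prec r_1^4R^{-1}$.

*The part $\hat\zeta$.* Group the bonds into blocks $I$ of length $r=\sqrt R$. Let $B_I$ be the concentric interval of length $3r$. In the block $I$, replace $f$ by $f_I=E[f|\mathcal G_{B_I}]$. By (5.2) and Cauchy-Schwarz, the total error is $\prec r_1^4r^{3/2}R^{-2}$.

Since $f_I$ is invariant under exchanges in $B_I$, the block now contributes
$$-2\nu\Big(f_Ig\,\Big(\sum_{x\in I}\tau_x\phi+\tau_{y'}\hat h-\tau_y\hat h\Big)\Big),$$
where $y,y'$ are the endpoints of $I$. We use Lemma 5.2 with the test function $f_Ig$. Its energy inside $B_I$ is at most that of $g$, and the last term of that lemma is negligible. The terms with $\phi$ sum to at most
$$n^{o(1)}r_1^{3/2}\|\phi\|_2R^{-1/2}\prec r_0^{-3/2}R^{-1/2}.$$

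For $\tau_y\hat h$ and $\tau_{y'}\hat h$, take conditional expectations on doubling intervals, ending with the interval of length $2r$ concentric with $I$. By (2.1), the two final conditional expectations coincide. By (2.2) and Lemma 5.2, each doubling costs $\prec r_1^5\,\mathcal E_{B_I}(g)^{1/2}$. Summing over the blocks gives $r_1^5(R/r)^{1/2}R^{-1}$.

Each of these bounds is at most $R^{-1/2-1/100}$. ∎

### 6.4. Expansion to third order

For local functions $f,f_1,\dots,f_i$, let $\langle f;f_1;\dots;f_i\rangle_\sigma$ be the joint cumulant of $f,\Gamma_{f_1},\dots,\Gamma_{f_i}$ under $\nu_\sigma$. It is a polynomial in $\sigma$. It involves only the translates that are connected to the support of $f$, and it is unchanged if $f$ is replaced by some $f'\sim f$.

Suppose that all the supports lie in $[-C\ell,C\ell]$ and that $i\ge1$. For complex $\sigma$ with $|\sigma-\rho|\le\ell^{-1/2}$, Hölder's inequality gives
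$$|\langle f;f_1;\dots;f_i\rangle_\sigma|\le C\|f-\nu(f)\|_2\prod_{k=1}^i\Big\|\sum_{|x|\le C'\ell}\tau_x(f_k-\nu(f_k))\Big\|_p,\tag{6.6}$$
with $p$ depending on $i$. By Cauchy's formula, each derivative at $\rho$ costs a factor $\ell^{1/2}$.

We look for $\varphi=\varepsilon g_1+\varepsilon^2g_2+\varepsilon^3g_3$. Put $X_i=\nabla_0\Gamma_{g_i}$. Then $W=\Gamma_w$, with
$$w=(c+\varepsilon\tilde a)\,e^{\varepsilon X_1+\varepsilon^2X_2+\varepsilon^3X_3}-c-\varepsilon a=\sum_{i\ge1}\varepsilon^iw_i.$$
For $i\le3$ we have $w_i=cX_i+V_i\sim Sg_i+V_i$, where
$$V_1=\tilde a-a,\qquad V_2=\tilde aX_1+\tfrac12cX_1^2,\qquad V_3=(\tilde a+cX_1)X_2+\tfrac12\tilde aX_1^2+\tfrac16cX_1^3.$$

**Proposition 6.3.** *Let $(b_1,b_2,b_3)=(\frac92,3,\frac32)$. We can choose $g_i=\sum_Rg_{i,R}$, where $g_{i,R}$ is a piece of scale $R$ and size $R^{2-b_i}$, so that $w_i\sim\phi_i$ with $\phi_i$ $\ell$-local and $\phi_i\prec\ell^{-b_i}$. Moreover,*
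$$\|g_{3,R}\|_4\prec R^{1/2-\beta},\qquad\|\phi_3\|_4\prec\ell^{-3/2-\beta}.$$

*Proof.* The function $V_1$ is null, so we obtain $g_1$ by applying Theorem 6.1 to $-V_1$. Write $X_{i,R}=\nabla_0\Gamma_{g_{i,R}}$. By (6.5), $X_{1,R}\prec R^{-3/2}$. Once $g_2$ has been built, also $X_{2,R}\prec1$.

Let $i=2$ or $3$. Expand each monomial of $V_i$ over scales, and single out a factor of largest scale $R$. This writes $V_i$ as a sum of terms $\zeta X_{1,R}$, with $\zeta\prec c$ being $R$-local. For $i=3$ there are also the terms
$$\Big(\tilde a+c\sum_{R'\le R}X_{1,R'}\Big)X_{2,R},$$
to which Lemma 6.2(2) applies. Hence
$$V_i\sim\sum_R(Su_R+v_R),\qquad u_R=-R^2v_R,\qquad v_R\prec R^{-b_i},$$
where the $u_R$ are pieces. For $i=3$, we also have $\|v_R\|_4\prec R^{-3/2-\beta}$.

Before applying Theorem 6.1, we must adjust the coefficients $\mathfrak m_k$. Let $\Phi_I=\sum_{x\in I}\tau_x\varphi$, with $I$ a large interval. The function $we^{\Phi_I}$ is antisymmetric under the exchange of $0$ and $1$. Thus $\nu_\sigma(we^{\Phi_I})=0$ for all $\varepsilon$ and $\sigma$. Dividing by $\nu_\sigma(e^{\Phi_I})$ and expanding in $\varepsilon$, we find
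$$\nu_\sigma(V_2)=-\langle\phi_1;g_1\rangle_\sigma,$$
$$\nu_\sigma(V_3)=-\langle\phi_2;g_1\rangle_\sigma-\langle\phi_1;g_2\rangle_\sigma-\tfrac12\langle\phi_1;g_1;g_1\rangle_\sigma.$$
The functions $g_1$ and $g_2$ are regular. So (6.6) gives $\mathfrak m_k(V_2)\prec\ell^{k/2-4}$ and $\mathfrak m_k(V_3)\prec\ell^{k/2-5/2}$.

Let $b=3$ if $i=2$, and $b=\frac32+\beta$ if $i=3$. For $k\le8$, put $s_k(R)=\sum_{R'\le R}\mathfrak m_k(v_{R'})$. Then
$$s_k(R)\prec R^{k/2-b}.$$
For $k\ge2b$, this follows by summing the bounds $\mathfrak m_k(v_{R'})\prec R'^{\,k/2-b}$. For $k<2b$, it follows by subtracting the scales $R'>R$ from $\mathfrak m_k(V_i)$.

Let $y_R=\sum_{k\le8}s_k(R)\,\mathbf b_{k,[-4R,4R]}$ and $y_{1/2}=0$. Then $y_R\prec R^{-b}$. The function $v_R-y_R+y_{R/2}$ satisfies the bounds stated for $v_R$, and its $\mathfrak m_k$ vanish for $k\le8$.

Apply Theorem 6.1 to each of these functions, from the scale of its support up to $\ell$. Those whose support already exceeds $\ell$ are left in the remainder, as is the last $y_R$. The input at scale $R$ contributes $(R/R')^{9/2}R^{-b_i}\le R'^{-b_i}$ to the remainder at scale $R'$. In $L^4$, the same holds with $b$ in place of $b_i$. We take for $g_i$ the negative of the sum of the $u_R$ and of the resulting pieces. ∎

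## 7. Second order Boltzmann-Gibbs principle

### 7.1. The measure $\mu$

Take $\varphi$ from Proposition 6.3, and centre it. Then $\varphi\prec n^{-1/2}$, and
$$\ell\|\varphi\|_\infty\le n^{-1/7},\qquad\|\Phi_I\|_p\le C_p(|I|/n)^{1/2}\tag{7.1}$$
for every interval $I$. The second bound follows from (2.3). Indeed, the pieces of $g_1$ satisfy the bounds of Theorem 6.1, which do not depend on $n$, while $g_2$ and $g_3$ contribute $\prec(n^{-1}+n^{-3/2}\ell)|I|^{1/2}$.

*Proof of Proposition 4.2(1) and (2).* The sums of $\tau_x\varphi$ over consecutive blocks of length $\ell$ are centred, bounded by $1$, and have variance $O(\ell/n)$. They have a bounded range of dependence. Hence $\nu(e^{s\Phi_I})\le C_s$ for all real $s$, uniformly in $I$. This gives the moment bounds.

Up to $o(1)$ in $L^2$, $\Phi$ equals $\varepsilon\Gamma_{g_1}$. By (2.3), $g_1$ may be approximated by a fixed local function, uniformly in $n$. So $\Phi$ and the density field are jointly asymptotically Gaussian under $\nu$. They are asymptotically independent, because $\mathfrak m_1(g_1)$ is negligible. The field therefore has the same limit under $\mu$ as under $\nu$.

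Finally, (6.5) gives $X_1,X_2\prec1$ and $X_3\prec\ell^{3/2}$. Therefore
$$\mathsf r_0^*-c-\varepsilon(\tilde a+cX_1)\prec n^{-1+3\kappa_0/2}\,c,$$
which proves (2). ∎

For a local function $f$, we approximate its mean under the tilted measures by the polynomial
$$\Theta_f(\sigma)=\sum_{i=0}^N\frac1{i!}\langle f;\varphi;\dots;\varphi\rangle_\sigma,$$
where the $i$-th term contains $i$ copies of $\varphi$. Put $\vartheta(f)=\max_{k\le2}|\partial_\sigma^k\Theta_f|$. The polynomial $\Theta_f$ is linear in $f$ and invariant under $\sim$. It has two further properties.

First, $\Theta_{Q_r}$ does not depend on $r$. Indeed, no chain of $N$ translates of $\varphi$ connects the two sites in a term of $Q_r$. So its cumulants factorize into one-site cumulants.

Second, suppose that $f$ is supported in $[-C\ell,C\ell]$ and that $fe^\Phi$ is antisymmetric under an exchange. Then
$$\vartheta(f)\le n^{-20}\|f\|_\infty.\tag{7.2}$$
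To see this, take $I$ of length $C'\ell$ around the support of $f$. Then $\Theta_f(\sigma)$ is the Taylor polynomial of degree $N$ of
$$s\mapsto\nu_\sigma(fe^{s\Phi_I})/\nu_\sigma(e^{s\Phi_I}),$$
evaluated at $s=1$. By (7.1), this function is analytic and bounded by $C\|f\|_\infty$ for $|s|\le n^{1/8}$ and $|\sigma-\rho|\le\ell^{-1/2}$. It vanishes at $s=1$. Cauchy's formula gives (7.2).

### 7.2. Equivalence of ensembles

Throughout, $2<q'<q\le4$ are fixed. For a polynomial $P=\sum_kP_kz^k$, define
$$|P|_R=\sum_k|P_k|(k/R)^{k/2},\qquad0^0=1.$$

**Lemma 7.1.** *Let $f$ be supported in an interval of length $r\ge\ell$. Let $B$ be a concentric interval of length $R$, with $Cr\le R\le n/C$. Then*
$$\|\mu(f|\mathcal G_B)\|_{q'}\le C|\Theta_f|_{R/C}+C\|f\|_q(R/n)^{N/2},$$
$$|\Theta_f|_{R/C}\le C\vartheta(f)+C\|f\|_q(r/R)^{3/2}.$$

*Proof.* We use three elementary facts.

(a) $|PP'|_R\le|P|_{R/2}|P'|_{R/2}$, since $(k+k')^{k+k'}\le2^{k+k'}k^kk'^{k'}$.

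(b) If $P=\nu_\sigma(u)$ and $u$ depends on $r'$ sites, then $|P_k|(k/R)^{k/2}\le(er'/R)^{k/2}\|u\|_2$.

(c) If $u$ is supported in $B$, then $\|E[u|\mathcal G_B]\|_4\le|\nu_\sigma(u)|_{R/C}$, by (2.1) and hypercontractivity.

Let $\Phi^B$ be the sum of the terms of $\Phi$ that meet $B$. Then
$$\mu(f|\mathcal G_B)=E[fe^{\Phi^B}|\mathcal G_B]\,/\,E[e^{\Phi^B}|\mathcal G_B].$$
The inverse of the denominator is bounded in every $L^p$, by Jensen's inequality. In the numerator, replace the exponential by its Taylor polynomial of degree $N$. By (7.1), this costs $C\|f\|_q(R/n)^{N/2}$.

Freeze the sites outside $B$. By the relation between moments and cumulants, the $\nu_\sigma$-mean of the new integrand is
$$\sum_{i+i'\le N}K_iZ_{i'}.$$
Here $K_i$ is the $i$-th term of $\Theta_f$, and $Z_{i'}=\nu_\sigma((\Phi^B)^{i'})/i'!$.

Writing products of means as means of products of disjoint translates, $K_i$ is the mean of a function of $Cr$ sites. This function has $L^2$ norm at most $C\|f\|_q(r/n)^{i/2}$. Fact (b) gives $|K_i|_{R/C}\le C\|f\|_q(r/n)^{i/2}$, and also the second inequality of the lemma.

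To bound $Z_{i'}$, split $\Phi^B$ into a large but fixed number of sums over shorter intervals. Each product of $i'\le N$ such sums depends on a small fraction of the sites of $B$. By (b) and (7.1), $|Z_{i'}|_{R/C}$ is at most $C_p(R/n)^{i'/2}$ in every $L^p$ norm over the frozen sites.

Finally, write the sum above as
$$\Theta_f\sum_{i'\le N}Z_{i'}-\sum_{i,i'\le N,\ i+i'>N}K_iZ_{i'},$$
and apply (a), (c) and Hölder's inequality. ∎

### 7.3. Replacement estimates

**Lemma 7.2.** *Let $\sum_x(|\theta_x|+\theta_x^2)\le Cn$.*

1. *If $f$ is supported in $[-C\ell,C\ell]$, then*
$$\Big\|\sum_x\theta_x\tau_xf\Big\|_*\le Cn^{-1/2+\kappa_0/2}\,\ell^{3/2}\,\|f-\nu(f)\|_q+Cn\,\vartheta(f).$$
2. *If $\ell\le r\le r'\le2r\le n/C$, then $\big\|\sum_x\theta_x\tau_x(Q_r-Q_{r'})\big\|_*\le C\sqrt{r/n}$.*

*Proof.* Lemma 5.1 also holds for $\mu$. Indeed, each configuration on the path is obtained by cutting $\eta$ into a bounded number of intervals and rearranging them. Since $\Phi$ is translation invariant, it changes by at most $C\ell\|\varphi\|_\infty\le1$.

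Let $|B|=R\ge\ell$, $\mu(u|\mathcal G_B)=0$ and $\psi=d\mu/d\nu$. Apply (5.1) to $u\psi$. By the inequalities of Burkholder and Hölder,
$$\nu\Big(\psi^{-1}\sum_id_i^2\Big)\le C\|u\|_{q'}^2.$$
Splitting according to $\mathcal O_B$, we get
$$|\mu(uf')|\le C\|u\|_{q'}\Big(R\,\mathcal E_{\mu,B}(f')^{1/2}+e^{-R/C}\mu(f'^2)^{1/2}\Big).$$
Summing over translates yields the first of the two bounds
$$\Big\|\sum_x\theta_x\tau_xu\Big\|_*\le Cn^{-1/2}R^{3/2}\|u\|_{q'},\qquad\Big\|\sum_x\theta_x\tau_xu'\Big\|_*\le Cn\|u'\|_{q'}.\tag{7.3}$$
The second holds for any $u'$, by the triangle inequality.

For (1), telescope $f$ through the functions $\mu(f|\mathcal G_B)$, doubling $|B|$ from $C\ell$ up to $n^{1-\kappa_0/4}$. Apply the first bound of (7.3) to the differences and the second to the last term. Estimate all the norms by Lemma 7.1. The errors $(R/n)^{N/2}$ are at most $n^{-5}$. Finally, $|\nu(f)|\le\vartheta(f)+C\|f-\nu(f)\|_q$ by (6.6), which lets us centre $f$ in the bound.

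For (2), let $f=Q_r-Q_{r'}$. Then $\Theta_f=0$ and $\|f\|_q\le C/r$. A single step with $R=Cr$ gives the bound $C\sqrt{r/n}+C(n/r)(r/n)^{N/2}$. ∎

### 7.4. Proof of Proposition 4.2(3)

Write $w=\sum_{i\le3}\varepsilon^iw_i+\varepsilon^4w_4+w_{\ge5}$. By (6.5) and Proposition 6.3,
$$\|\sqrt c\,X_{i,R}\|_2\prec R^{-\beta/2}\quad(i=1,2,3).$$
Recall also that $X_1,X_2\prec1$ and $\varepsilon X_3\prec n^{3\kappa_0/2}$. It follows that $\|w_{\ge5}\|_2\prec n^{-5/2+3\kappa_0/2}$.

The term $w_4$ is a polynomial in the $X_i$, of degree one in $X_3$, and its coefficients vanish where $c$ does. Dropping the scales $R>\sqrt\ell$ changes it by $\prec\ell^{-\beta/4}$ in $L^2$. What remains is $\sqrt\ell$-local and has $L^2$ norm $\prec1$. By (2.3), the average $\bar w_4$ of $\ell$ consecutive translates of $w_4$ therefore satisfies
$$\|\bar w_4-\nu(\bar w_4)\|_2\prec\ell^{-\beta/4}.$$

Thus $w\sim w'=\sum_{i\le3}\varepsilon^i\phi_i+\varepsilon^4\bar w_4+w_{\ge5}$, and
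$$n^{3/2}\ell^{3/2}\|w'-\nu(w')\|_2\prec\frac n{\ell^3}+\frac{n^{1/2}}{\ell^{3/2}}+\ell^{-\beta}+n^{3\kappa_0/2}\ell^{-\beta/4}+n^{-1/2+3\kappa_0}\prec n^{-3\kappa_0/2}.$$
The supremum norm of $w'$ is polynomial in $n$. So, for $q>2$ close enough to $2$,
$$\|w'-\nu(w')\|_q\le n^{-3/2-\kappa_0}\ell^{-3/2}.$$
By (7.2), $\vartheta(w')=\vartheta(w)\le Cn^{-20}$. Lemma 7.2(1) with $\theta\equiv1$ gives $\|W\|_*\le Cn^{-2-\kappa_0/2}$. ∎

### 7.5. Proof of Theorem 4.3

If $f$ is regular, the average $\bar f$ of $\ell$ consecutive translates of $f$ satisfies $\bar f-\nu(f)\prec\ell^{-1/2}$. Apply (6.6) to $\bar f$. For $k\le2$ we obtain
$$\partial^k_\sigma\big(\Theta_f-\nu_\sigma(f)\big)\prec n^{-1/2}\ell^{k/2}=o(1),\tag{7.4}$$
$$\partial_\sigma\big(\Theta_f-\nu_\sigma(f)-\varepsilon\langle f;g_1\rangle_\sigma\big)\prec\ell/n=o(n^{-1/2}).\tag{7.5}$$
The functions $1$, $\bar\eta_0$ and $Q_\ell$ are regular, with means $1$, $\sigma-\rho$ and $(\sigma-\rho)^2$. By (7.4), for every $f$ there are unique numbers $\alpha_0(f),\alpha_1(f),\alpha_2(f)$ such that
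$$f^\circ=f-\alpha_0-\alpha_1\bar\eta_0-\alpha_2Q_\ell\quad\text{satisfies}\quad\vartheta(f^\circ)=0.$$
They are linear in $f$ and bounded by $C\vartheta(f)$. Item (3) follows from (7.2). The first two claims of item (2) follow from (6.6) and (7.4).

For $f=\mathsf f$, we use (7.5). Note that $\partial_\sigma\langle Q_\ell;g_1\rangle_\sigma=2\langle\bar\eta_0;g_1\rangle_\rho$, which is negligible because $\mathfrak m_1(g_1)$ is. Together with Proposition 4.1, this gives
$$\alpha_1(\mathsf f)=F'(\rho)+\varepsilon\,\partial_\sigma\langle\mathsf f-F'(\rho)\bar\eta_0\,;g_1\rangle_\sigma+o(n^{-1/2}).$$
The coefficient of $\varepsilon$ converges to a constant $\mathbf v_*$. Indeed, up to negligible errors it is a partial sum of a series that does not depend on $n$. By (6.4) and Hölder's inequality, the terms of this series satisfy
$$|\partial_\sigma\langle Ag_R;g_{1,R'}\rangle_\sigma|\le C\max(R,R')^{3/2+\kappa}R^{-3}R'^{-5/2}.$$
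The terms involving $a\mathsf e$ and $\bar\eta_0$ obey the same bound with $R=1$.

In the reflection symmetric case, $j$ and $V_1$ are odd. We may then replace the pieces of $g$ and $g_1$ by their odd parts throughout the construction. This makes $\mathsf f$ even, and $\bar\eta_0$ is even up to a translation. Their covariances with $\Gamma_{g_1}$ vanish, so $\mathbf v_*=0$.

It remains to prove (1). The function $f^\circ$ is regular. Replacing it by its average $\overline{f^\circ}$ amounts to averaging the weights $\theta$. This costs $\prec\ell/\sqrt n$ in $L^2(\mu)$. Lemma 7.2(1) then gives
$$\Big\|\sum_x\theta_x\tau_x\overline{f^\circ}\Big\|_*\prec n^{-1/2+\kappa_0/2}\,\ell\longrightarrow0.$$
The constant $\alpha_0$ disappears, since $\sum\theta_x=0$. Finally, we pass from $Q_\ell$ to $Q_{\delta n}$ by doubling the box. By Lemma 7.2(2), the errors form a geometric series with sum at most $C\sqrt\delta$. ∎

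## References

[AL] M. Avellaneda, F.-H. Lin, Compactness methods in the theory of homogenization, *Comm. Pure Appl. Math.* 40 (1987).

[BG] L. Bertini, G. Giacomin, Stochastic Burgers and KPZ equations from particle systems, *Comm. Math. Phys.* 183 (1997).

[BGS] O. Blondel, P. Gonçalves, M. Simon, Convergence to the stochastic Burgers equation from a degenerate microscopic dynamics, arXiv:1603.08975.

[BT] L. Bertini, C. Toninelli, Exclusion processes with degenerate rates: convergence to equilibrium and tagged particle, *J. Stat. Phys.* 117 (2004).

[F] T. Funaki, Equilibrium fluctuations for lattice gas, in *Itô's Stochastic Calculus and Probability Theory*, Springer, 1996.

[FGW] T. Funaki, C. Gu, H. Wang, Quantitative homogenization and hydrodynamic limit of non-gradient exclusion process, arXiv:2404.12234.

[FUY] T. Funaki, K. Uchiyama, H.-T. Yau, Hydrodynamic limit for lattice gas reversible under Bernoulli measures, in *Nonlinear Stochastic PDEs*, IMA Vol. 77, 1996.

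[GJ] P. Gonçalves, M. Jara, Nonlinear fluctuations of weakly asymmetric interacting particle systems, *Arch. Ration. Mech. Anal.* 212 (2014).

[GJSe] P. Gonçalves, M. Jara, S. Sethuraman, A stochastic Burgers equation from a class of microscopic interactions, *Ann. Probab.* 43 (2015).

[GJSi] P. Gonçalves, M. Jara, M. Simon, Second order Boltzmann-Gibbs principle for polynomial functions and applications, arXiv:1507.06076.

[GLT] P. Gonçalves, C. Landim, C. Toninelli, Hydrodynamic limit for a particle system with degenerate rates, arXiv:0704.2242.

[GP] M. Gubinelli, N. Perkowski, Energy solutions of KPZ are unique, *J. Amer. Math. Soc.* 31 (2018).

[GRS] P. Gonçalves, M. C. Ricciuti, G. M. Schütz, Stochastic Burgers equation from non-product stationary measures via a generalised second-order Boltzmann-Gibbs principle, arXiv:2510.13549.

[GuJ] M. Gubinelli, M. Jara, Regularization by noise and stochastic Burgers equations, *Stoch. PDE: Anal. Comput.* 1 (2013).

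[GY] C. Gu, L. Yang, Relaxation to equilibrium of conservative dynamics II: non-gradient exclusion processes, arXiv:2509.20797.

[JLQY] E. Janvresse, C. Landim, J. Quastel, H.-T. Yau, Relaxation to equilibrium of conservative dynamics I: zero-range processes, *Ann. Probab.* 27 (1999).

[JS] J. Jacod, A. N. Shiryaev, *Limit Theorems for Stochastic Processes*, 2nd ed., Springer, 2003.

[KLO] T. Komorowski, C. Landim, S. Olla, *Fluctuations in Markov Processes*, Springer, 2012.

[KPZ] M. Kardar, G. Parisi, Y.-C. Zhang, Dynamic scaling of growing interfaces, *Phys. Rev. Lett.* 56 (1986).

[Sh] A. Shapira, Noncooperative models of kinetically constrained lattice gases, arXiv:2301.13559.

[SVY] S. Sethuraman, S. R. S. Varadhan, H.-T. Yau, Diffusive limit of a tagged particle in asymmetric simple exclusion processes, *Comm. Pure Appl. Math.* 53 (2000).

[V] S. R. S. Varadhan, Nonlinear diffusion limit for a system with nearest neighbor interactions II, in *Asymptotic Problems in Probability Theory*, Pitman Res. Notes 283, 1993.

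[Y] K. Yang, KPZ equation from ASEP plus general speed-change drift, arXiv:2409.10513.
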